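\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\vol}{vol}

\title{Random planar maps converge to supercritical\\ Liouville quantum gravity and CLE$_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ang and Gwynne coupled the supercritical Liouville quantum gravity disk with a nested CLE$_4$, and conjectured that this coupling is the scaling limit of an explicit family of infinite loop-decorated triangulations. We prove such a scaling limit for every central charge in $(1,25)$, with the maps embedded by Riemann uniformization. The nested loops, parametrized by length, converge in $L^2$, jointly with their perimeters and the areas they enclose. Our inputs are the decomposition of the critical quantum disk along CLE$_4$ and the recent convergence theorem for spherical FK maps with $q=4$. Our main tool is that the uniformizing map is a holomorphic function of the twists with which the loop interiors are glued in.
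\end{abstract}

\tableofcontents

\section{Introduction}

Liouville quantum gravity (LQG) is a family of random surfaces indexed by a background charge $Q>0$, or by the central charge $1+6Q^2$. Most of the theory concerns $Q\ge2$. The \textbf{supercritical} range $Q\in(0,2)$, with central charge in $(1,25)$, is the one relevant to Polyakov's strings in dimensions $2$ to $24$. These surfaces have infinitely many ends and carry no natural area measure \cite{BGS}. We assume familiarity with the Gaussian free field (GFF) and the conformal loop ensemble CLE$_4$.

LQG is expected to describe large random planar maps. Convergence under a conformal embedding is known for several models, including mated-CRT maps \cite{GMS}, tree-weighted maps \cite{HY}, and FK maps up to the critical value $Q=2$ \cite{OAI}. To our knowledge, no such result is in the literature for $Q<2$.

Building on \cite{MSW}, Ang and Gwynne \cite{AG1} showed that an independent CLE$_4$ cuts a critical LQG disk into conditionally independent critical disks. They used this in \cite{AG2} to couple a supercritical disk with a nested CLE$_4$. In that coupling the length of a loop measured from inside is $e^{\pm\beta}$ times its length measured from outside, where
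\[
\beta=\pi\sqrt{4-Q^2}/Q .
\]
They also proposed a discrete model and conjectured that it converges to this coupling \cite[Section 3.2]{AG2}. Convergence of the perimeters alone was proved for a version of the model in \cite[Proposition 4.13]{BGS}, and a form of the conjecture for the Tutte embedding is \cite[Conjecture 6.7]{GS}. The purpose of this paper is to prove that the embedded maps converge.

We first recall the model. Consider rooted planar maps with an external face of degree $p$ and triangular internal faces, decorated by disjoint dual loops which visit every triangle. The \textbf{critical disk} of perimeter $p$ is sampled with weight $x^{\#\text{triangles}}2^{\#\text{loops}}$, where $x=1/(4\sqrt2)$. The triangles visited by a loop form a \textbf{ring}, with an outer perimeter $j$ and an inner perimeter $j'$. Removing the outermost rings and their contents leaves the \textbf{gasket}, whose internal faces we call \textbf{holes}. Given the gasket, the holes are filled independently. A hole of degree $j$ receives a random $j'$, a uniform ring with perimeters $(j,j')$, and a critical disk of perimeter $j'$.

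The \textbf{supercritical disk} is built by the same recursion from gaskets with the same law, except that
\begin{equation}\label{rule}
j'=\lfloor e^{\sigma\beta}j\rfloor,\qquad \text{$\sigma$ an independent uniform sign.}
\end{equation}
The resulting map is typically infinite. We label holes by finite words: $\emptyset$ is the whole disk, and $vi$ is the $i$th largest hole of the gasket inside $v$.

To embed the map, stop after $N$ generations of rings and make each triangle equilateral. Close each remaining hole, and the external face, with a \textbf{cap}: a round disk glued proportionally to arc length, or equivalently a half-infinite flat cylinder. Identify the external cap with $\{|z|\ge1\}$, and let $f$ be the conformal map from the resulting sphere to the Riemann sphere with $f(z)=z+O(1/z)$. Let $\eta_p^v:\R/\Z\to\mathbb C$ be the image of the boundary of hole $v$, traversed at constant speed from a uniform point. Let $k_v,k_v'$ be the perimeters of its ring, and $A_p^v$ the Euclidean area of the image of the disk inside that ring.

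\begin{thm}\label{main}
Let $Q\in(0,2)$, and let $N=N_p\to\infty$ at any rate as $p\to\infty$. Let $(\D,\Phi,\Gamma)$ be the supercritical LQG disk of unit boundary length, coupled with nested CLE$_4$. Let $\eta^v$ be its loops, parametrized proportionally to LQG length from uniform points, with outer lengths $L_v$, inner lengths $L_v'$ and interiors $U_v$. There is a random conformal map $\Xi$ from $\D$ onto a Jordan domain such that
\[
\big(\eta^v_p,\ k_v/p,\ k_v'/p,\ A_p^v\big)_v\longrightarrow\big(\Xi\circ\eta^v,\ L_v,\ L_v',\ \area \Xi(U_v)\big)_v
\]
in law, for the product topology on copies of $L^2(\R/\Z)\times\R^3$.
\end{thm}

In particular, the counting measures on all the loops, divided by $p$, converge jointly to the supercritical length measures. The map $\Xi$ only changes the embedding of the limiting LQG surface. Since $N_p$ is arbitrary, the loops also converge under the embeddings of the infinite maps obtained as subsequential limits in law when $N\to\infty$ with $p$ fixed.

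Along the way we deduce a disk version of the sphere theorem of \cite{OAI}. Here we follow \cite{OAI} and realize each triangle as a rhombus made of two equilateral triangles. Their common side joins the midpoint of the uncrossed side to the opposite vertex.

\begin{thm}\label{crit}
For the critical disk made of rhombi, the conclusion of Theorem~\ref{main} holds with $N=\infty$, the critical LQG disk, and an independent nested CLE$_4$. In this case the loops and the boundary curve converge uniformly. For each $\ep>0$, the set of labels of holes with diameter above $\ep$ is tight. The curve $\partial\Xi(\D)$ has zero area.
\end{thm}

Theorem~\ref{main} does not follow from this by absolute continuity, because every ring is changed, at every scale. We compare both models with a third surface, in which all but finitely many gaskets are replaced by caps. The comparison rests on the mean value property in the twist parameter. Holomorphic dependence on this parameter is classical, but we have not seen it used in this way for planar maps. Our use of the Efron--Stein inequality follows \cite{DMS}, and Lemma~\ref{squares} is close in spirit to the homogenization results of \cite{ARST,IM}.

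\begin{remark}
We do not prove uniform convergence of the loops for $Q<2$, convergence under the Tutte embedding, or convergence of graph distances. The main theorem of the preprint \cite{OAI} is used as a black box. The rule \eqref{rule} can be replaced by any rule such that $\log(j'/j)$ converges in law to $\sigma\beta$ and, for some $\Theta,c,C>0$,
\begin{equation}\label{tail}
\mathbb P[j'=i]\le Ce^{-c(i+j)}\qquad\text{whenever } i\notin[j/\Theta,\Theta j].
\end{equation}
\end{remark}

\section{Preliminaries}

\subsection{Critical and supercritical LQG}

Let $\Phi_2$ be the field of the critical LQG disk with unit boundary length, with area measure $\mu$ and length measure $\nu$. Let $\Gamma$ be an independent nested CLE$_4$. We label the children of each loop in decreasing order of $\nu$-length.

\begin{thm}[{\cite[Theorem 1.1]{AG1}}]\label{source}
Given the lengths of the outermost loops, the surfaces they enclose are independent critical LQG disks with these boundary lengths.
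\end{thm}

Give the loops independent uniform signs $\sigma_v$, and let $\Psi$ be the zero-boundary GFF whose level loops are $\Gamma$ with these signs. The supercritical disk of \cite{AG2} is $\Phi=\frac Q2\Phi_2+\frac12\sqrt{4-Q^2}\,\Psi$. Its outer length measure on loop $v$ is $\exp(\beta\sum_u\sigma_u)\,\nu$, where $u$ ranges over the loops strictly surrounding $v$. The inner length measure is $e^{\beta\sigma_v}$ times the outer one.

We use the following facts about an independent nested CLE$_4$ on a critical LQG field which is locally absolutely continuous with respect to the GFF, modulo constants.
\begin{enumerate}[(F1)]
\item The loops are disjoint, simple and locally finite. They have zero area and zero $\mu$-mass. The children of a loop fill its interior up to a Lebesgue null set. Finite unions of loops, and their conformal images, are conformally removable, by the local criterion of \cite{KMS}.
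\item The measure $\mu$ has full support and no atoms, and it determines the field \cite{BSS,Vi}. The length $\nu$ on a loop has full support and no atoms, and can be computed from either side \cite{HP,AG1}. So $\nu$ is determined by the conformal class of the interior equipped with $\mu$, and also by that of the exterior.
\item Couple two samples, and suppose that a random conformal map between inner neighborhoods of two loop arcs preserves $\mu$ and multiplies $\nu$ by a constant $c$. Then $c=1$.
\item Every loop has a descendant with the following property. The empirical law of its $r$ longest children, each rescaled to unit length and decorated by the loops inside it, converges as $r\to\infty$ to the law of the surface $(\D,\Phi_2,\Gamma)$.
\end{enumerate}
For (F3), let $A_t$ be the $\mu$-mass cut off by the hyperbolic geodesic over an arc of length $t$ starting at a $\nu$-typical point. Zooming in at this point gives a quantum wedge \cite{HP}, asymptotically independent of the original surface. So $t^{-2}A_t$ has a limit law on $(0,\infty)$ which is unaffected by conditioning. In uniformizing coordinates the conformal map extends across the arc, so it changes $A_t$ by a factor tending to $1$ in probability. The limit law is therefore invariant under multiplication by $c^2$.

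For (F4), Theorem~\ref{source} and the law of large numbers give the property for every loop on the critical disk. It is local and unaffected by additive constants. It transfers because the children of a loop form a CLE$_4$, and the disk field on a small ball is equivalent to the GFF modulo constants.

\subsection{The critical $O(2)$ model}

Let $F_k$ be the partition function of the critical disk, and put $W_k=(2x)^kF_k$. By \cite{DHPW},
\begin{equation}\label{Wasym}
W_k\sim \frac{8}{\pi^2}\frac{\log k}{k^2}.
\end{equation}
The gasket is a Boltzmann map with face weights $g_j=2\sum_{i}\binom{j+i-1}{i}x^{j+i}F_{i}$, and the summands give the law of $j'$ \cite{BBG,DHPW}. This law is negative binomial with mean $j$, weighted by $W_i$. So it satisfies \eqref{tail}, and $j'/j\to1$ in probability.

Let $M_n$ be the loop-decorated triangulation of the sphere with $2n$ triangles, weighted by $2^{\#\text{loops}}$ and made of rhombi. This is the flag surface of the FK map with $q=4$ and $n$ edges.

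\begin{thm}[{\cite[Sections 1--2]{OAI}}]\label{box}
Uniformize $M_n$ by sending three uniform points to $0,1,\infty$. The normalized area measure and the loops converge jointly in law to the area measure of the unit-area critical LQG sphere and an independent nested CLE$_4$. The loops converge uniformly up to reparametrization, with a matching of all loops of diameter above any fixed threshold. The largest diameter of a triangle tends to $0$. Away from the three points, the limiting field is locally absolutely continuous with respect to the GFF, modulo constants.
\end{thm}

Let $z_n$ be $x^{2n}$ times the rooted partition function of $M_n$. The following calculation uses the solution of Gaudin and Kostov \cite{GK}.

\begin{lem}\label{Z}
We have $\sum_{n\ge N}z_n\sim C/(N\log^2N)$.
\end{lem}

\begin{proof}
Replace $x$ by $t<x$, and put $c=1/(2t)$. By the one-cut lemma and the gasket decomposition \cite{BBG,DHPW}, we have $F_k(t)=\int_a^b(c-w)^k\rho(w)\,dw$ for a H\"older density $\rho$. Here $a>0$ because $F_k(t)\le F_k(x)$. Moreover $H(s)=\int 2w\rho(w)(w^2-s)^{-1}dw$ is bounded, and
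\[
H(s+i0)+H(s-i0)=c-\sqrt s\qquad\text{on }[a^2,b^2].
\]
Hence $H(s)=\frac12\sqrt{(s-a^2)(s-b^2)}\,\big\langle\frac{c-\sqrt u}{s-u}\big\rangle$, where $u$ has the arcsine law on $[a^2,b^2]$. Put $\kappa=a^2/b^2$ and $m_i=\int w^i\rho$, and let $K,E$ be the complete elliptic integrals with parameter $1-\kappa$. Expanding $H$ at $\infty$ and evaluating it at $0$ gives
\[
c=\frac{2bE}\pi,\qquad m_1=\frac{b^3}{12\pi}\big((1+\kappa)E-2\kappa K\big),\qquad m_{-1}=\frac14\Big(c-\frac{2aK}\pi\Big).
\]
Integrating the jump relation against $w\rho(w)$ and $\rho(w)/w$, and symmetrizing, gives $m_2=cm_1$ and $2m_{-1}^2=cm_{-1}-1$. Therefore
\[
\delta:=1-32t^2=\frac{\kappa K^2}{E^2},\qquad F_2(t)=c^2-\frac{\pi^2c^4}{96}\,G,\qquad G=\frac{(1+\kappa)E-2\kappa K}{E^3}.
\]
With $L=\log(4/\sqrt\kappa)$, the usual expansions give $\delta=\kappa L^2+O(\kappa^2L^3)$ and $G=1-3\kappa L+\frac32\kappa+O(\kappa^2L^2)$, and they can be differentiated. Thus $d^2F_2/d\delta^2\sim C/(\delta\log^2\delta)$. Gluing the two boundary edges shows that $F_2-1$ is proportional to $\sum z_n(1-\delta)^n$. Karamata's theorem gives $\sum_{n\le N}n^2z_n\sim CN/\log^2N$, and we sum by parts.
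\end{proof}

\subsection{Conformal conventions}

A \textbf{state} is a sphere glued from finitely many flat polygons, cylinders and caps, with a local coordinate at a base point. This coordinate normalizes its uniformizing map $f$, as in the introduction. Areas and diameters always refer to images under $f$. For a cap $P$ with chart $\phi:\D\to f(P)$, we put $\crad(P)=|\phi'(0)|$. The state has a \textbf{flat exterior} if the base point is the center of an external cap. The rest of the state is then mapped into $\{|z|\le2\}$, and its area is at most $\pi$.

We use Koebe's distortion theorem and the standard properties of quasiconformal maps \cite{AIM}. We also use the following result of David \cite{Da,Tu}.
\begin{enumerate}
\item[(D)] Let $h(z)=z+O(1/z)$ be a homeomorphism of distortion $K$, conformal for $|z|>2$, with $\int_{|z|<2}e^{\lambda K}\le A$. Then $h$ and $h^{-1}$ are equicontinuous and send sets of small area to sets of small area, with bounds depending only on $\lambda$ and $A$. If $\{K>1\}$ has small area, then $h$ is uniformly close to the identity.
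\end{enumerate}

To \textbf{prepare} a ring, we make two changes. First, at each corner of its boundary, we rescale the angle in a sector of small fixed radius so that the total angle becomes $\pi$. We leave an angle $\pi/6$ next to each boundary edge untouched. Each boundary circle now has a flat collar of fixed width. The distortion at a corner is $O(1+t)$, where $t$ is the number of triangles meeting there. Second, we shift the gluing along each boundary circle by an independent uniform fraction of an edge. This is a quasiconformal change inside the collars, with a universal constant. The laws of rings and disks are invariant under re-rooting. So the two \textbf{twists} of a prepared ring are uniform and independent of everything else.

\section{Proof of the main results}

\subsection{Outline of the proof}

Sections~\ref{s-twist}--\ref{s-peel} contain tools which apply to both models. The key one is Lemma~\ref{jensen}: filling caps with arbitrary surfaces, glued with uniform twists, barely moves the rest of the embedding if the caps have small total area. In Section~\ref{s-crit} we prove Theorem~\ref{crit}.

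To use Lemma~\ref{jensen} we need an \emph{absorption} estimate: a filling retains, on average, a fixed fraction of the area of the cap it replaces, whatever lies outside. Section~\ref{s-abs} reduces this to a lower bound for disks with flat exterior. Section~\ref{s-ref} builds a reference state from finitely many capped gaskets, which has the same limit in both models. We split off $M$ almost disjoint families of its caps, such that filling the other caps has little effect.

In Section~\ref{s-end} these families are used twice. If supercritical fillings lost almost all their area, then that area would be pushed into each of the $M$ families, and would be absorbed $M$ times. This proves absorption by induction on the depth. Absorption then implies that one of the families has small area, so it too can be filled with little effect.

\subsection{Averaging over twists}\label{s-twist}

Consider a seam with a flat collar on one side. Twisting it by an angle $\theta$ and inserting a flat cylinder of modulus $\ep$ is plumbing with parameter $q=e^{-\ep+i\theta}$; we say that the seam is \textbf{grafted}. At $q=0$ the inner surface is replaced by a cap. The uniformizing map is holomorphic in $q$ in a neighborhood of the closed unit disk.

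A \textbf{step} consists of finitely many independent operations of two kinds:
\begin{itemize}
\item replacing a cap by a surface, glued with a uniform twist;
\item removing a grafted cylinder, and choosing the new twist from the Poisson kernel at $q$.
\end{itemize}
In both cases the old value of $q$ is replaced by a sample from its harmonic measure. Write $B_0$ for the part removed and $B$ for the part inserted. Let $\psi=f\circ f_0^{-1}$ compare the old and new embeddings on the common part.

\begin{lem}\label{jensen}
Condition on the initial state and on the inserted surfaces.
\begin{enumerate}[(a)]
\item We have $\E\psi(z)=z$ and $\E\log|\psi'(z)|=0$. The area of any subset of the common part, and $\crad^2$ of any remaining cap, increase in mean.
\item We have $\E\int|\psi'-1|^2=\area(B_0)-\E\area(B)$.
\item If a cap $P$ is replaced by $Y$, then $\E\area(Y)$ is at least $\crad(P)^2$ times the area of $Y$ with flat exterior.
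\item For states with flat exterior there is a universal function $\omega$, with $\omega(0+)=0$, such that $\E|\psi(z_0)-z_0|\le\omega(\area B_0)$ for every $z_0$ in the common part with $|z_0|\le 2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the mean value property. Since $\psi=z+O(1/z)$, conservation of area gives $\int(|\psi'|^2-1)=\area(B_0)-\area(B)$. With $\E\psi'=1$ this gives (b). For (c), on $Y$ we have $f=\phi(0)+q\phi'(0)f^\flat+O(q^2)$, where $f^\flat$ is the embedding with flat exterior. Apply Parseval's identity in $q$.

For (d), put $\alpha=\area(B_0)$. The argument for (b), applied to $\psi^2=z^2+\mathrm{const}+O(1/z)$, gives $\E\int|\psi\psi'-z|^2\le\int_{B_0}|z|^2\le4\alpha$. Since $\psi-z=(\psi\psi'-z)-\psi(\psi'-1)$, we get $\E\int_{|z|<3}|\psi-z|^2\le C\alpha$. Put $X=\psi(z_0)$. The function $|\psi'(z)|^2/|\psi(z)-X|$ is plurisubharmonic in the parameters $q$, so its mean is at least $1/|z-z_0|$. Integrate this against $\chi(z)=(1-|z-z_0|)_+$ and substitute $w=\psi(z)$. By the bounds just proved, and because $1/|w-X|$ is locally in $L^{3/2}$,
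\[
\E\int\frac{\chi(w)}{|w-X|}\,d^2w\ \ge\ \int\frac{\chi(w)}{|w-z_0|}\,d^2w-o(1)\qquad\text{as }\alpha\to0.
\]
The integral on the left has a strict maximum at $X=z_0$, which proves (d).
\end{proof}

\begin{lem}\label{squares}
Fix $M$. Take a state with flat exterior and a square grid of mesh $\rho$ in the plane. Shrink each cell about its center by the factor $1-1/(2M)$. If a step only fills caps contained in the shrunken cells, then $\E\sup|\psi(z)-z|\to0$ as $\rho\to0$, uniformly in the state and the fillings.
\end{lem}

\begin{proof}
The map $\psi$ is univalent outside the shrunken cells. So, outside slightly larger squares $S$, it agrees with a normalized $K(M)$-quasiconformal map. The images $V$ of these squares are disjoint, satisfy $\diam(V)^2\le C\area(V)$, and have diameter at most $\delta=C\rho^a$ for some $a>0$. Resampling the twists in one square composes $\psi$ with a normalized map which is univalent off $V$. Such a map moves $w$ by at most $C\diam(V)^2/(\diam V+\operatorname{dist}(w,V))$. For $z$ on a grid line, the Efron--Stein inequality gives
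\[
\E|\psi(z)-z|^2\le C\,\E\int_{|w|<5}\min\Big\{1,\frac{\delta^2}{|w-\psi(z)|^2}\Big\}\,d^2w\le C\delta^2\log(1/\delta).
\]
Equicontinuity makes this uniform on the grid lines, and every other point stays inside the image of its cell.
\end{proof}

\begin{lem}\label{linear}
Suppose that two states agree outside regions $Y_1,Y_2$. Let $g$ be a $W^{1,2}_{\rm loc}$ function on the first state which equals $f_2$ outside $Y_1$. Then $\int|\nabla(f_1-g)|^2\le C\int|\bar\partial g|^2$. In particular, $\area(Y_1)\le C\int_{Y_1}|\nabla g|^2$.
\end{lem}

\begin{proof}
The function $u=f_1-g$ is in $W^{1,2}$ of a closed surface, so $\int|\partial u|^2=\int|\bar\partial u|^2=\int|\bar\partial g|^2$.
\end{proof}

\subsection{Rings}

Given its perimeters, a ring is a uniform cyclic word in two letters, recording which boundary each triangle rests on. We call it \textbf{extreme} if $j'\notin[j/\Theta,\Theta j]$. The next two lemmas hold for both models and both shapes of triangle.

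\begin{lem}\label{prep}
\begin{enumerate}[(a)]
\item For a disk with flat exterior, let $h$ compare the embeddings before and after any family of rings is prepared. The distortion of $h$ satisfies $\E\int_{|z|<2}e^{\lambda K}\le C$, with $\lambda,C$ independent of the perimeter, the depth and the family. In particular, $h$ tends uniformly to the identity if the total area of these rings tends to $0$.
\item In any surrounding state, preparing further rings inside a filling multiplies its expected area by at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix everything outside a hole, and let $R$ be its ring. It suffices to prove
\begin{equation}\label{tips}
\E\int_Re^{\lambda K}\le C\,\E\area(R).
\end{equation}
Summing over rings then gives (a), using (D), and gives (b), using Lemma~\ref{linear}.

Suppose first that $R$ is not extreme. Call a stretch of $m$ consecutive triangles a window. Given everything else and the number of letters of each kind, the word in a window is uniform. Any two such words can be drawn as triangulations of the same trapezoid. They are therefore related by a $Cm^C$-quasiconformal map which fixes the boundary. By Lemma~\ref{linear}, the areas of the window under the two words differ by a factor at most $Cm^C$.

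Consider a corner where $t$ triangles meet, with $t$ large, and the window formed by these triangles. Double this window repeatedly until it is the whole ring. The frequency of the rarer letter starts near $0$ and ends bounded below. So for some $i$ it increases by at least $c2^{-i/4}$ between the lengths $2^it$ and $2^{i+1}t$. Given the counts in the larger window, this has probability at most $2\exp(-c2^{i/2}t)$, by Hoeffding's inequality. Each triangle lies in at most $m$ windows of length $m$. Hence the expected area near all such corners is at most
\[
\sum_iC(2^it)^C\exp(-c2^{i/2}t)\ \E\area(R)\le Ce^{-ct}\,\E\area(R).
\]
This gives \eqref{tips} for non-extreme rings.

For an extreme ring, compare with an independent filling of the hole whose ring $R_2$ has $j'\le Cj$. Cut off $f_2$ to a constant inside the outer collar of $R_2$, and transplant it to $R$. Lemma~\ref{linear} gives $\area(R)\le C(j+j')^C\area(R_2)$. Since $K\le C(j+j')$, we conclude by \eqref{tail}.
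\end{proof}

\begin{lem}\label{ring}
Replace a cap $P$ of perimeter $j$, in any state, by a prepared ring whose inside is capped. The expected area of the ring and its inner cap is at least $c\area(P)$. With flat exterior, the charts of the external and inner caps converge locally uniformly to rotations, in probability as $j\to\infty$.
\end{lem}

\begin{proof}
For bounded $j$, apply Lemma~\ref{jensen}(a) to the outer collar, regarded as a part of $P$ which is retained. Otherwise condition on non-extreme perimeters. Let $Y$ be the ring with its inner cap, and view $P$ as $(\R/j\Z)\times[0,\infty)$.

Cut the word into blocks, each made of a run of outer letters followed by a run of inner letters. Map the strip $\{y\le1\}$ onto the ring block by block, linearly on the sides of each block. The distortion is polynomial in the length of the block. This induces a piecewise linear map $\varphi$ onto the inner boundary. Map $\{y\ge1\}$ onto the inner cap by the Beurling--Ahlfors extension of $\varphi$, normalized to be conformal when $\varphi$ is linear. Its distortion at $(s,1+y)$ is polynomially bounded by the ratios of the increments of $\varphi$ over the four quarters of $[s-y,s+y]$. These ratios have bounded moments by Hoeffding's inequality. They tend to $1$ if $y\ge\ep j$ and $j\to\infty$.

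After the uniform twist we obtain a homeomorphism $H:Y\to P$, equal to the identity on the boundary, whose distortion $K(z)$ has bounded mean at each $z\in P$. Put $u=f_0\circ H$. The integral $\frac i2\int_Ydf\wedge d\bar u$ depends only on boundary values. By Lemma~\ref{jensen}(a), its mean is $\area(P)$. Cauchy--Schwarz gives
\[
\area(P)^2\le \E\area(Y)\cdot\E\int_PK|f_0'|^2\le C\,\E\area(Y)\,\area(P).
\]
With flat exterior, $\E\int|\bar\partial u|^2\le\E\int_P(K-1)|f_0'|^2\to0$. The last assertion follows from Lemma~\ref{linear}.
\end{proof}

\subsection{Peeling}\label{s-peel}

We use the peeling process of the gasket \cite{Bu}. Put $\mathsf n(j-2)=g_j(2x)^{2-j}$ for $j\ge1$ and $\mathsf n(-i-2)=8x^2W_i$ for $i\ge0$. By \eqref{Wasym}, $\mathsf n(d)\sim C\log|d|/d^2$ as $d\to\pm\infty$. Tutte's equation reads
\[
W_\ell=\sum_{d\ge-\ell/2-1}\mathsf n(d)\,W_{\ell+d},
\]
where the term $d=-\ell/2-1$, if present, is halved. Dividing by $W_\ell$ and letting $\ell\to\infty$ shows that $\mathsf n$ is a probability measure. Next, sum the equation against $\chi(\ell/m)$, for a smooth bump $\chi$ on $[4,5]$. Steps with $|d|>m$ and second order Taylor terms contribute $O(W_m\log m)$. The first order term is $\sum_{|d|\le m}d\,\mathsf n(d)$ times a quantity of order $W_m$, since $\int\chi'(y)y^{-2}dy>0$. Therefore
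\begin{equation}\label{drift}
\sum_{|d|\le m}d\,\mathsf n(d)=O(\log m),\qquad\sum_{|d|\le m}d^2\mathsf n(d)=O(m\log m).
\end{equation}

The \textbf{exploration at scale $m$} starts by peeling a given boundary edge. If it reveals a face, it moves to the left or right end of the new boundary, according to a fair coin. If it glues two edges, it swallows the smaller side and moves to the next edge on that side. It stops after the first step which changes the perimeter by more than $m$. The unexplored part is the \textbf{remainder}. Given their perimeters, the remainder and the swallowed parts are independent Boltzmann gaskets.

\begin{lem}\label{peel}
\begin{enumerate}[(a)]
\item Given $\eta>0$, let $m/k$ be small enough and $m$ large. For a gasket of perimeter $k$, with probability at least $1-\eta$, the exploration touches at most $\eta k$ boundary edges and changes the perimeter by at most $\eta k$. On this event the final perimeter has point probabilities at most $C/m$. The law of the steps is within $\eta$, in total variation, of a law which does not depend on $k$. If $|k'-k|/m$ is small enough, the explorations for $k$ and $k'$ can be coupled to have equal remainders with probability at least $1-3\eta$.
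\item Start at the middle of a boundary arc of $40m$ edges. The exploration can be aborted in such a way that it touches at most one boundary edge outside this arc, and the following hold. With probability at least $c$, it swallows a region of perimeter in $[3m,4m]$ whose boundary contains $m$ consecutive edges of the arc. For each $j\in[2m,Am]$, it reveals a face of degree $j$ with probability at least $c_A/m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L,R$ be the changes in the boundary length on the two sides. Consider the walk with steps of law $\mathsf n$, each assigned to $L$ or $R$ by a fair coin. A path on which $L,R\ge-k/4$ has its probability under this walk, multiplied by $W_{k+L+R}/W_k$. For the walk, the first step larger than $m$ comes after a geometric time with mean of order $m/\log m$. By \eqref{drift} and Kolmogorov's inequality, $L$ and $R$ are $O(m)$ in probability up to that time. They stay in $[-m,m]$ before that time with probability at least $c$. The last step is independent of the past. Its law has point masses at most $C/m$, and is almost invariant under shifts by $o(m)$, by regular variation. This gives (a). For (b), abort when $|L|$ or $|R|$ exceeds $m$. Before that time at most $2m$ edges on each side are new.
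\end{proof}

Let $D_k$ be the critical disk, and let $\vol$ denote half the number of triangles.

\begin{lem}\label{volume}
Suppose that $k,N\to\infty$ and $\mathbb P[\vol D_k\ge N]\ge c$. If $j/k$ is bounded below, then $\mathbb P[\vol D_j\ge N/2]$ is bounded below. If $j/k\to\infty$, then $\vol(D_j)/N\to\infty$ in probability.
\end{lem}

\begin{proof}
Explore $D_k$ with $m/k$ small, and then explore the remainder. The two explored parts have almost the same law. So the first remainder has volume at least $N/2$ with probability at least $c/4$. By Lemma~\ref{peel}(a), a disk whose perimeter is uniform on $[k/2,2k]$ then has volume at least $N/2$ with probability bounded below. By Lemma~\ref{peel}(b), $D_j$ contains such a disk inside one of its rings with probability bounded below. If $j/k\to\infty$, we can make a diverging number of attempts on disjoint arcs, since each attempt spoils at most one other arc.
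\end{proof}

\subsection{Proof of Theorem~\ref{crit}}\label{s-crit}

We first show that uniform convergence survives grafting and capping.

\begin{lem}\label{T}
Consider random states with a fixed finite number of prepared rings. Suppose that the two boundary curves of each ring, at constant speed, converge uniformly in law to a common curve, up to a shift of the parameter. Suppose that the limit curves are bounded, disjoint and simple, have zero area, and have removable union. Graft some of the seams with modulus $\ep$, or cap them on either side.

Then the maps comparing the old and new embeddings converge jointly with the curves, uniformly on the closure of each complementary component. The limit maps are injective, and are functions of the parametrized limit curves. The new limit curves have zero area. Finally, the expected area of the grafted cylinders tends to $0$, if we first pass to the limit and then let $\ep\to0$.
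\end{lem}

\begin{proof}
Add independent uniform twists $u$. This preserves the law, so the maps $h^u$ comparing the two embeddings are tight for uniform convergence on each closed component. Take two subsequential limits with the same initial curves and the same $u$. They differ by a normalized homeomorphism which is conformal off a removable set, so they are equal. Hence, in a coupling where the curves converge, $h^u$ converges in probability to a function of the limit curves and $u$.

The grafted and capped embeddings are Poisson integrals of $h^u$, or its Taylor coefficients at $q=0$ as in the proof of Lemma~\ref{jensen}(c). So they converge too. They are injective by Hurwitz's theorem, applied to differences of values at two points.

By Lemma~\ref{jensen}(b), the expected area of the cylinders is the mean squared Dirichlet distance between $h^u$ and its Poisson integral. Away from the curves, this tends to $0$ with $\ep$. Near the curves both maps have small energy: $h^u$ because the limit curves have zero area, and its Poisson integral by convexity. Lastly, by Lemma~\ref{jensen}(a), a thin neighborhood of a new curve has no more expected area than in the state with a much thinner graft. So the new curves have zero area.
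\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
Let $\mathbb P_N$ be the law of $M_n$ when $n\ge N$ is chosen with probability proportional to $z_n$. Send the root to $\infty$ and divide volumes by $N$. By Theorem~\ref{box} and Lemma~\ref{Z}, this converges to the critical sphere with an independent total area of density $t^{-2}$ on $(1,\infty)$. We call a sequence of random spheres \emph{regular} if its laws are contiguous with respect to $\mathbb P_N$. A hole is \emph{macroscopic} if its volume is of order $N$. By (F1) and (F2), this is equivalent to having diameter of order $1$.

\medskip\noindent\emph{Step 1: holes with independent fillings.}
Color the holes red or blue by fair coins. Let $E$ be the event that some loop has exterior volume in $[N,2N)$ and two red children of volume at least $N$. There is at most one such loop, because the exterior of a second one would have volume at least $2N$. The limiting probability of $E$ is positive, since the root is a $\mu$-typical point and the total area has full support. Changing the fillings of the blue children preserves $E$ and the constraint $n\ge N$. So, given $E$ and everything else, they are filled independently as in the critical disk. We condition on $E$ from now on. The same independence then holds for the children of any descendant of a blue hole, specified by its label.

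\medskip\noindent\emph{Step 2: macroscopic holes are those of large degree.}
Suppose that two regular spheres agree outside one of these holes. If the hole is microscopic in the first, then it is surrounded by annuli of diverging modulus, with volume of order $N$ outside them. These annuli are also present in the second sphere. Since $\mu$ has no atoms, the hole is microscopic there too. If it is macroscopic in both, its limiting LQG lengths agree, by (F2). We refer to these two facts as $(\ast)$.

For a family of independently filled holes, let $p_i$ be the conditional probability that hole $i$ has volume at least $\delta N$. We claim that $p_i$ is bounded below, in probability, for all holes which do have this volume. Otherwise, with positive probability, there is a set $I$ with $\max_Ip_i\to0$ and $\sum_Ip_i\in[c,2c]$. Choose $\iota\in I$ with probability proportional to $p_\iota$, independently of the fillings. It is microscopic with high probability. Resample its filling, conditioned to have volume at least $\delta N$. The new law has density at most $c^{-1}\#\{i\in I:\vol\ge\delta N\}$, so it is regular. This contradicts $(\ast)$. Conversely, if $p_i$ is bounded below, then $(\ast)$ shows that hole $i$ is macroscopic with high probability.

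Now fix a sequence $k\to\infty$, and take $N$ to be $A$ times the median of $\vol D_k$, for a fixed rational $A>0$. By the previous paragraph and Lemma~\ref{volume}, the macroscopic blue holes, and their macroscopic descendants, are exactly those whose degree is of order $k$. In particular their labels are tight. Lemma~\ref{peel}(b), applied inside the largest blue hole, gives for each $B$ a regular sphere with a marked ring. Its inner perimeter $J$ is uniform on $[k/B,Bk]$, and given $J$ its interior is an independent copy of $D_J$.

\medskip\noindent\emph{Step 3: parametrizations.}
For a macroscopic hole, record the normalized LQG length as a monotone function of the discrete boundary parameter. Along a subsequence this converges to a probability measure $H$ on $\R/\Z$. Rotate the filling by a uniform number of edges, which preserves the law. The curves converge uniformly up to reparametrization, so the conformal maps between corresponding sides converge uniformly. By (F2), in both spheres the lengths computed from the two sides agree. Hence $H$ is invariant under a uniform rotation, so it is Lebesgue measure. Thus the boundary of the hole, at constant speed, converges uniformly to the loop parametrized by LQG length. The same holds for the inner boundary of its ring, since the word is uniform.

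\medskip\noindent\emph{Step 4: tightness for every perimeter.}
Let $X_j$ be the following data for $D_j$ with flat exterior: the parametrized boundary curve, the volume measure divided by $N$, and the parametrized loops with their perimeters divided by $k$. We work modulo rotations and shifts of the parameters. We use the uniform and Prokhorov distances, and match the loops of diameter above each threshold. Prepare the marked ring from Step 2. Then \eqref{tips}, (D) and Lemma~\ref{T} show that $X_J$ is tight, and that its limiting boundary curves are simple.

Let $j$ be of order $k$, and let $H_r$ be the half-disk of radius $rj$ about the root in the external cylinder. We claim that its image has small diameter in probability as $r\to0$, uniformly in $j$. Explore from the opposite boundary edge, with $m/j$ small and fixed. Off an event of small probability, the perimeter of the remainder has bounded density with respect to $J$, so its data are tight. In its embedding, $H_r$ is surrounded by an annulus of large modulus which meets the external cap only in $H_{1/8}$. This annulus is also present in the embedding of $D_j$, which proves the claim.

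Now explore from the root, as in Lemma~\ref{peel}(a). Outside $H_{\sqrt\eta}$, the external caps of $D_j$ and of the remainder are related by a quasiconformal map which matches their common edges. Its distortion tends to $1$ as $\eta\to0$. By the claim, the two embeddings are uniformly close, and the explored part has small diameter. It also has small volume, because many almost independent copies of it fit inside $D_J$. So $X_j$ is close to the data of the remainder. By Lemma~\ref{peel}(a), along a subsequence the law of $X_{\lfloor yk\rfloor}$ converges to a law $\mathcal L_y$, locally uniformly in $y>0$, and $\mathcal L_y$ is continuous in $y$.

\medskip\noindent\emph{Step 5: perimeters are LQG lengths.}
Consider one of our holes, with limiting rescaled degree $Y$. By $(\ast)$, two conditionally independent fillings have the same limiting LQG length. So this length is a deterministic function $\lambda(Y)$. Compare the disk with a remainder, whose rescaled perimeter $Y'$ has an absolutely continuous law. On their common boundary arc, the two LQG length measures are $\lambda(Y)/Y$ and $\lambda(Y')/Y'$ times the discrete length. By (F3) these constants are equal. Since nearby perimeters can be coupled to have the same remainder, $\lambda(y)/y$ is almost everywhere equal to a constant. Hence $\lambda(Y)/Y$ equals this constant for each of our holes. By scaling, it has the form $\varrho/\sqrt A$.

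\medskip\noindent\emph{Step 6: the limit.}
Let $\widetilde{\mathcal L}_y$ be $\mathcal L_y$ rescaled to unit LQG boundary length. It does not depend on $A$. By Step 5, the largest blue hole converges to the longest blue loop. By Lemma~\ref{T}, its LQG length $\Lambda$ and its rescaled data converge to functions of the limiting sphere. Their joint law therefore depends neither on $A$ nor on the subsequence. Given $\Lambda$, the rescaled data have law $\widetilde{\mathcal L}_{\Lambda\sqrt A/\varrho}$. Varying $A$ and using continuity, we see that $\widetilde{\mathcal L}_y$ is a single law $\mathcal M$, independent of $y$ and of the subsequence.

The children of every descendant of this loop are thus, after rescaling, independent samples from $\mathcal M$. By (F4), $\mathcal M$ is the law of an embedding $\Xi$ of the critical disk with an independent nested CLE$_4$. The boundary curve is simple and has zero area by Lemma~\ref{T}. Areas converge because all the limit curves have zero area.
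\end{proof}

By Theorem~\ref{crit} and (F1), the rings of any fixed number of generations have total area tending to $0$. By Lemma~\ref{prep}, the theorem remains true if these rings are prepared. We call a gasket with flat exterior and all holes capped a \textbf{capped gasket}. By Lemma~\ref{jensen}(a), its embedding is the conditional expectation of the prepared critical one. So its boundary curves are equicontinuous in probability, and its holes of high rank have uniformly small diameter.

\subsection{Absorption}\label{s-abs}

\begin{lem}\label{H}
There is a constant $C$ such that the following holds for every large $m_0$. Let $P$ be a cap of perimeter $k$ in any state, surrounded by the inner collar $A$ of a prepared ring. Replace $P$ by a gasket with a uniform twist and all holes capped. Then
\[
\area(P)\le C(m_0)\area(A)+C\,\E\sum_{\deg F\ge m_0}\crad(F)^2,
\]
where the sum is over the new caps.
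\end{lem}

\begin{proof}
\emph{Step 1: corridors.}
Take a capped gasket of perimeter in $[3m,4m]$, and a uniformly placed boundary arc $J$ of $m$ edges. Keep only the rectangle $J\times[0,4m]$ of the external cylinder. We claim that, with probability at least $c$, the center of this rectangle is joined to the center of the largest cap by a path whose $c$-neighborhood in the plane lies in what is kept. On the same event, this cap has $\crad\ge c$ and degree of order $m$.

Pass to a subsequential limit, in which the external chart $g$ converges uniformly. The largest cap does not degenerate, since its area is at least the conditional mean area of its filling. Let $U$ be the component of the complement of the closed exterior which contains its center. Suppose that a point of $\partial U$ has two preimages under $g$. Then they bound an arc whose image meets $\partial U$ only at that point. These arcs are disjoint for different points, so some point of $\partial U$ has a unique preimage. That preimage lies in the interior of $J$ with probability at least $1/4$, and then a path through it has the required property. The degree is of order $m$ by Theorem~\ref{crit}.

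\emph{Step 2: corridors are dense.}
Let $m\le k/C$, and graft a cylinder of height $4m$ around the gasket of perimeter $k$. Let $\Omega$ be the simply connected domain formed by the cylinder and the gasket with its caps. Let $w_s$ be the point at height $2m$ above the boundary point $s$, and take derivatives in the flat coordinate.

Call $s$ \emph{good} if there is a cap $F$, of degree in $[m/R,Rm]$, with two properties. Its center is within hyperbolic distance $R$ of $w_s$ in $\Omega$, and $\crad(F)\ge m|f'(w_s)|/R$ for every univalent $f$ on $\Omega$. Let $d(s)$ be the distance from $s$ to the good points, divided by $m$.

Apply Lemma~\ref{peel}(b) on disjoint arcs, in order of distance from $s$. Each attempt spoils at most one other arc. By Step 1 and Koebe's theorem, for $R$ large, each unspoiled attempt produces a good point with probability at least $c$. So $d(s)$ has an exponential tail, up to the number of available arcs. Hence the average $\bar d$ of $d(s)$ over $s$ is at most $C$ with probability at least $1/2$.

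Take a maximal $m$-separated set of good points. The corresponding $w_s$ are uniformly separated in the hyperbolic metric of $\Omega$, because they lie at distance $2m$ from $\partial\Omega$. So each $F$ serves a bounded number of them. By Koebe's theorem along the cylinder,
\[
\sum_{m/R\le\deg F\le Rm}\crad(F)^2\ \ge\ cm\int|f'(w_s)|^2e^{-Cd(s)}\,ds .
\]

\emph{Step 3: averaging.}
Now measure $s$ in the coordinate of the outside, so that $d(s)$ becomes $d(s-u)$, where $u$ is the twist. The mean of $\log|f'(w_s)|$ over $u$ is $\log|f_0'(s+2im)|$, where $f_0$ is the embedding with the cap $P$. Put $G(y)=\int|f_0'(s+iy)|^2ds$. By Jensen's inequality, the mean of the right side above is at least $cm\,G(2m)e^{-C\bar d}$. Removing the graft increases the mean of the left side. Thus
\[
mG(2m)\le C\,\E\sum_{m/R\le\deg F\le Rm}\crad(F)^2 .
\]
The function $G(y)e^{4\pi y/k}$ is decreasing, also across the collar, and $\area(P)=\int_0^\infty G$. The range $y\le Cm_0$ contributes at most $C(m_0)\area(A)$. For the rest, sum the last display over a geometric sequence of values of $m$ with disjoint ranges of degrees.
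\end{proof}

In either model, let $Y^N$ be the filling of a hole stopped after $N$ generations of rings, with its first ring prepared. Thus $Y^0$ is a cap. Let $c_N$ be the infimum of $\E\area(Y^N)/\area(P)$ over all states and all caps $P$. Let $a_N(k)$ be the expected area, with flat exterior, of the disk of perimeter $k$ whose holes are filled with $N$ generations of unprepared rings. In the critical model we allow $N=\infty$.

By Lemma~\ref{jensen}(a), the same bound applies to several caps at once. Filling a family of caps gives expected area at least $c_N$ times their total area, and later steps can only increase this.

\begin{prop}\label{rec}
There is $c>0$ such that, for every large $m$ and some $c(m)>0$,
\[
c_{N+2}\ge\min\Big\{c(m),\ c\inf_{k\ge m}a_N(k)\Big\}\qquad\text{for all }N.
\]
Also $c_1>0$. In the critical model, $c_\infty>0$.
\end{prop}

\begin{proof}
By Lemma~\ref{prep}(b), we may prepare the second generation of rings. Insert the first ring (Lemma~\ref{ring}), and then the gasket (Lemma~\ref{H}). This already gives $c_1>0$. Now fill each cap $F$ of degree at least $\Theta m$. By Lemma~\ref{jensen}(c), used at both seams of its ring, and Lemma~\ref{ring}, the filling has expected area at least $c\crad(F)^2\inf_{k\ge m}a_N(k)$. In the critical model, $a_\infty(k)$ is bounded below for large $k$ by Theorem~\ref{crit}.
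\end{proof}

\subsection{The reference state}\label{s-ref}

\begin{lem}\label{gasket}
As $k\to\infty$, the capped gasket converges in law, with uniform convergence of its parametrized boundary curves, jointly with the degrees divided by $k$. The limit curves are disjoint and have zero area. The caps of rank above $r$ have small total area and uniformly small diameter as $r\to\infty$.
\end{lem}

\begin{proof}
Start from the prepared critical disk, and cap only its $r$ largest holes. This state converges by Lemma~\ref{T}. The other holes have small expected area in it, by Lemma~\ref{jensen}(a) and (F1). Since $c_\infty>0$, they still have small expected area after they are capped. By Lemma~\ref{jensen}(d) and equicontinuity, capping them moves each fixed curve by a uniformly small amount. This proves convergence. A thin collar inside a cap, or inside the exterior, has no more expected area than when all other holes are filled. So the limit curves have zero area by Lemma~\ref{T}.

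For disjointness, graft the outer seams of all first-generation rings with modulus $\ep$. The cylinders have small total expected area when $\ep$ is small. For the $r$ largest holes this follows from Lemma~\ref{T}, and for the others from $c_\infty>0$. By Lemma~\ref{jensen}(d) and equicontinuity, any two fixed curves of the grafted state are close to those of the critical disk. So they stay apart with high probability. On the gasket, the grafted and capped embeddings differ by a normalized $K(\ep)$-quasiconformal map. Hence these curves also stay apart in the capped gasket.
\end{proof}

Let $T$ be a finite set of labels which contains $\emptyset$ and is closed under taking parents. In either model, let $S_T$ be the disk with flat exterior in which the rings of all holes of the gaskets in $T$ are prepared. We assume that the depth $N$ exceeds that of $T$. The \textbf{reference state} $\mathcal R=\mathcal R(T,\ep)$ is obtained by grafting both seams of each ring in $T$ with modulus $\ep$, and capping all the other holes of these gaskets. A single step leads from $\mathcal R$ to $S_T$. Let $Z$ be the union of the rings and grafted cylinders of $\mathcal R$.

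\begin{lem}\label{ref}
As the perimeter tends to $\infty$, the curves of $\mathcal R$, the areas they enclose, and the relative degrees of the holes in each gasket converge in law. The limit is the same in both models, and in the supercritical model it is independent of the signs. In this limit the following hold in probability.
\begin{enumerate}[(a)]
\item The largest diameter of a cap tends to $0$ as $T$ increases, uniformly in $\ep$.
\item For fixed $T$, the caps of rank above $r$ in their gasket have total area and largest diameter tending to $0$ as $r\to\infty$, uniformly in $\ep$. Also $\area(Z)\to0$ as $\ep\to0$.
\item For fixed $T$, the distance from a given cap to $Z$ is bounded below, uniformly in $\ep<1$.
\end{enumerate}
\end{lem}

\begin{proof}
The state $\mathcal R$ is plumbed, with $|q|=e^{-\ep}$ and uniform twists, from finitely many capped gaskets and capped rings. Given their perimeters, which all diverge, these are independent. They converge by Lemmas~\ref{gasket} and~\ref{ring}, to limits which do not depend on the model. Plumbing with $|q|<1$ is continuous under locally uniform convergence of the charts. This gives the first assertions.

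So it suffices to check (a) and (b) in the critical model. There the embedding of $\mathcal R$ is a conditional expectation of that of $S_T$, and the bounds on diameters follow from Theorem~\ref{crit}. The bounds on areas follow from $c_\infty>0$ and Lemma~\ref{T}.

For (c), Lemma~\ref{gasket} gives an annulus, of modulus bounded below, which separates the cap $P$ from $Z$. So its distance to $Z$ is at least a constant times $\crad(P)$. The mean of $\log\crad(P)$ over the twists is the sum of the corresponding quantities for the capped components along its ancestral line, minus $O(\ep|T|)$. This is tight, and $\crad(P)\le2$, so $\crad(P)$ is bounded below in probability.
\end{proof}

\begin{lem}\label{fam}
Fix $M$ and $\eta>0$. Take $T$ large, then $\ep$ small, and then the perimeter large. With probability at least $1-\eta$, for each $i\le M$ the caps of $\mathcal R$ can be divided into three classes $B_i,\Gamma_i,C_i$, determined by $\mathcal R$, with the following properties. Each cap lies in at most three of the $\Gamma_i$. Let $\Sigma_i$ be obtained from $\mathcal R$ by filling the caps in $B_i$. This step has $\E\sup|\psi(z)-z|\le\eta$, and $Z\cup C_i$ has area at most $\eta$ in $\Sigma_i$.
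\end{lem}

\begin{proof}
Choose $\rho$ by Lemma~\ref{squares}. Let grid $i$ be the grid of mesh $\rho$ shifted by $(i\rho/M,i\rho/M)$, with its lines thickened to width $\rho/(2M)$. By Lemma~\ref{ref}(a), take $T$ so large that all caps have diameter below $\rho/(2M)$. Each cap then meets at most two grids.

Choose $w_1>w_2>\dots>w_{M+1}$ successively, and then $\ep$, using Lemma~\ref{ref}(b) and (c). We require that, with high probability, the caps within distance $w_{i+1}$ of $Z$ lie within distance $w_i/2$ of $Z$. We also require that these caps and $Z$ have total area at most $c\eta w_i^2$. Let $C_i$ consist of these caps. Let $\Gamma_i$ consist of the other caps which meet grid $i$ or come within distance $w_i$ of $Z$. Let $B_i$ consist of the rest.

Lemma~\ref{squares} applies to $B_i$. The map $\psi$ is holomorphic and bounded on the $w_i$-neighborhood of $Z$, so $|\psi'|\le C/w_i$ on $Z\cup C_i$. This gives the bound on the area.
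\end{proof}

Let $\alpha_i$ be the area of $\Gamma_i$ in $\Sigma_i$, taken to be $0$ on the exceptional event. Put $\bar c_N=\min_{n\le N}c_n$, and $\bar c_\infty=c_\infty$ in the critical model. A single step leads from $\Sigma_i$ to $S_T$, so
\begin{equation}\label{pigeon}
\bar c_N\sum_{i=1}^M\E\alpha_i\le3\,\E\area(S_T)\le3\pi,
\end{equation}
where $\area(S_T)$ excludes the external cap.

\begin{lem}\label{close}
Suppose that $\inf_N\bar c_N>0$, or that we are in the critical model. Fix a label $v$. Take $T$ large, then $\ep$ small, and then the perimeter large. The two boundary curves of ring $v$, and the outer boundary curve, are then arbitrarily close in $\mathcal R$ and $S_T$, in $L^2$ and in probability. So are the areas they enclose. In the critical model the curves are uniformly close.
\end{lem}

\begin{proof}
Take $M$ large and $\eta$ small. By \eqref{pigeon}, some $i$ has $\E\alpha_i\le C/M$. The step from $\Sigma_i$ to $S_T$ removes a set of area at most $\alpha_i+\eta$. By Lemma~\ref{jensen}(d), each fixed point of a gasket moves little in mean. By Lemma~\ref{jensen}(b), each enclosed area changes by $O(\sqrt{\E\alpha_i+\eta})$ in mean. The step from $\mathcal R$ to $\Sigma_i$ moves all points little, by Lemma~\ref{fam}. This proves closeness in $L^2$.

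In the critical model, the curves of $S_T$ and their conditional expectations are equicontinuous, so they are uniformly close. By Lemma~\ref{ref}, in both models the curves of $\mathcal R$ are then uniformly close in law to those of Theorem~\ref{crit}, which have zero area. Hence the step from $\mathcal R$ to $\Sigma_i$ also changes the enclosed areas little.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s-end}

\begin{prop}\label{abs}
In the supercritical model, $\inf_Nc_N>0$.
\end{prop}

\begin{proof}
There is $r_0>0$ such that $\Xi(\D)$ contains a ball of radius $r_0$ with probability at least $3/4$. Fix $M$, and take $\eta$ small compared with $r_0^2$. By the critical case of Lemma~\ref{close}, and Lemmas~\ref{ref} and~\ref{fam}, the outer boundary of $\Sigma_i$ winds around a ball of radius $r_0/2$ with probability at least $1/2$.

The region inside this boundary consists of the fillings of $B_i$, the caps of $\Gamma_i$, and $Z\cup C_i$. The last set has area at most $\eta$. So, for a constant $a>0$ independent of $M$, one of two things happens for each $i$. Either the fillings of $B_i$ have expected area at least $a$, or $\E\alpha_i\ge a$. If the first happens for some $i$, then $\E\area(S_T)\ge a$ by Lemma~\ref{jensen}(a). Otherwise \eqref{pigeon} gives $\E\area(S_T)\ge aM\bar c_N/3$. By Lemma~\ref{prep}(b),
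\begin{equation}\label{gain}
a_N(k)\ge c'\min\{1,M\bar c_N\}\qquad\text{for }k\ge k_0(M),\ N\ge N_0(M),
\end{equation}
where $c'>0$ does not depend on $M$.

Choose $M\ge1/(cc')$, with $c$ from Proposition~\ref{rec}. That proposition and \eqref{gain} give $c_{N+2}\ge\min\{c'',\bar c_N\}$ for $N\ge N_0$, with $c''>0$. It remains to check that each $c_N$ is positive. The holes of a large capped gasket have expected total area bounded below, by Lemma~\ref{jensen}(b) and Theorem~\ref{crit}. So $a_N(k)$ is at least a constant times $c_N$ for large $k$. Positivity follows by induction from $c_0=1$, $c_1>0$ and Proposition~\ref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{abs}, Lemma~\ref{close} applies to both models. By Lemma~\ref{ref}, their reference states have the same limit. Fix finitely many labels, let $p\to\infty$, and then let $T$ increase. The corresponding curves, areas and relative degrees of the supercritical $S_T$ converge in law to the limits in Theorem~\ref{crit}, independently of the signs.

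The perimeter $k_v/p$ is the product of the relative degrees along the ancestral line of $v$, and of the ratios $k'_u/k_u$ for the strict ancestors $u\neq\emptyset$. These ratios converge to $e^{\beta\sigma_u}$. So $k_v/p$ and $k_v'/p$ converge, jointly with the rest, to $L_v$ and $L_v'$.

It remains to undo the preparation. Fix $T_0$. The rings prepared in $S_{T_0}$ lie in the union, over $v\in T_0$, of the disk inside ring $v$ minus the disks inside its $r$ largest holes. By the convergence of areas and (F1), this set has small area in $S_T$, if $r$ is large, then $T$ is large, and then $p$ is large. The bound in Lemma~\ref{prep}(a) does not depend on $T$. By (D), applied to the inverse map, these rings therefore have total area tending to $0$ in the unprepared embedding. By Lemma~\ref{prep}(a) again, the unprepared embedding and that of $S_{T_0}$ are uniformly close as $p\to\infty$. Their enclosed areas are close too, because the map between them is conformal off a set whose area tends to $0$ in both embeddings, so that Lemma~\ref{linear} applies with \eqref{tips}. Since $T_0$ is arbitrary, the theorem follows.
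\end{proof}

\end{document}
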